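# The symmetric traveling salesman polytope has diameter two for all large *n*

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grötschel and Padberg conjectured in 1985 that the graph of the symmetric traveling salesman polytope $S_n$ has diameter 2. The best upper bound so far was 4, due to Rispoli and Cosares. We prove the conjecture for all sufficiently large $n$. In fact, any two tours have $n^{(1-o(1))n}$ common neighbours.

## 1. Introduction

A *tour* on an $n$-element set $V$ is the edge set of a Hamiltonian cycle of the complete graph on $V$. The polytope $S_n$ is the convex hull of the incidence vectors of tours. Two tours are *adjacent*, or *neighbours*, if they span an edge of $S_n$.

Padberg and Rao [6] proved that the asymmetric traveling salesman polytope has diameter at most 2. Grötschel and Padberg [2] conjectured that $S_n$ also has diameter 2. The conjecture is among the open problems in Schrijver's book [9], and Theis recalls it in his study of the faces of $S_n$ [11]. One difficulty is that non-adjacency of tours is NP-complete (Papadimitriou [7]).

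The best previous bound is due to Rispoli and Cosares [8]. They showed that tours sharing a perfect matching are at distance at most 2, and that $\operatorname{diam}S_n\le4$. Later work treated related questions: the circuit diameter of $S_n$ [3], the polytope of pyramidal tours [1], and the pedigree polytope [4].

**Theorem 1.** *For every $\varepsilon>0$ and all sufficiently large $n$, any two tours have at least $n^{(1-\varepsilon)n}$ common neighbours on $S_n$. In particular, $\operatorname{diam}S_n=2$ for all sufficiently large $n$.*

The exponent is best possible, since there are only $(n-1)!/2$ tours. The threshold for $n$ is effective but enormous, and we do not settle the conjecture for the finitely many smaller $n$.

The lower bound on the diameter is easy. In the tour $H=(1,\dots,n)$, transpose the cities $2,3$, or the cities $5,6$, or both pairs. This gives tours $H_1,H_2,H_{12}$ with $\chi^H+\chi^{H_{12}}=\chi^{H_1}+\chi^{H_2}$, so $H$ and $H_{12}$ are not adjacent.

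**Outline.** Given tours $A$ and $B$, we construct a tour $C$. To prove that $C$ is adjacent to $H\in\{A,B\}$, we take a tour in the smallest face containing $H$ and $C$, assume that it agrees with $H$ on one edge, and propagate this agreement.

Agreement on the two $C$-edges at a vertex forces agreement on the two $H$-edges there, and conversely. We let the vertices alternate along $H$ between *receivers* and *senders*. Agreement then passes from receivers to senders along $H$, and from senders to receivers along $C$. Once it is known on linearly many edges, there is enough freedom to arrange this for $A$ and $B$ simultaneously.

A *starter* (Section 3) supplies these initial edges. As in the absorbing method, it also takes care of all leftovers. It causes an excess of receivers, which we cancel with *pumps* (Section 4). Random time labels determine the order of propagation.

**Tools.** We use two standard results.

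- **Efron–Stein inequality** [5, 10]. A function of $r$ independent random variables that changes by at most $c$ when one variable is changed has variance at most $rc^2$.
- **BEST theorem** [12]. A digraph, possibly with loops and parallel arcs, that has an Euler circuit and outdegrees $d_1,\dots,d_\nu\ge1$ has at least $\prod_i(d_i-1)!$ Euler circuits, counted up to cyclic shift.

**Conventions.** Throughout, $n$ is large and the tours $A,B$ are fixed. The letter $H$ denotes either of them, and $K$ denotes the other. Distances between vertices or vertex sets are measured in the graph $A\cup B$, which has maximum degree at most 4. We write $\Gamma_H(v)$ for the set of the two $H$-neighbours of $v$.

## 2. Certifying adjacency

For a tour $C\neq H$, let $\mathcal T=\mathcal T(H,C)$ be the set of tours in the smallest face of $S_n$ containing $H$ and $C$. By minimality, an affine inequality that is valid on $\mathcal T$ and tight at $H$ and $C$ is tight on all of $\mathcal T$. In particular,
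$$H\cap C\subseteq T\subseteq H\cup C\qquad\text{for all }T\in\mathcal T.$$

Given $T\in\mathcal T$, call an edge *good* if it is not in $T\triangle H$. Call a vertex *good* if all edges at it are good. Every edge outside $H\triangle C$ is good. At each vertex, $T\triangle H$ has equally many edges of $H\setminus C$ and of $C\setminus H$. This gives our first rule.

**(R1)** If both $H$-edges at $v$ are good, or both $C$-edges at $v$ are good, then $v$ is good.

For $e\in H\triangle C$, put $y_e(T)=1$ if $e$ is good and $y_e(T)=0$ otherwise. This is an affine function of $\chi^T$, with $y_e(H)=1$ and $y_e(C)=0$. Call $e$ and $f$ *equivalent*, written $e\sim f$, if $y_e=y_f$ on $\mathcal T$. Minimality of the face and the degree condition give two more rules.

**(R2)** If $y_e\le y_f$ on $\mathcal T$, then $e\sim f$.

**(R3)** If $v$ lies on exactly one edge of $H\cap C$, then the two edges of $H\triangle C$ at $v$ are equivalent.

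**Lemma 2.** *Let $r\in H\triangle C$. If $H$ is the only tour in $\mathcal T$ for which $r$ is good, then $H$ and $C$ are adjacent.*

*Proof.* We have $y_r\le y_e$ for all $e\in H\triangle C$. By (R2), all these edges are equivalent, so $\mathcal T=\{H,C\}$. ∎

## 3. The starter

We build $C$ by prescribing a linear forest, that is, a union of disjoint paths, and extending it. A vertex of degree $d$ in such a forest has $2-d$ *stubs*. Once $C$ is chosen, we identify each stub with the edge of $C$ that occupies it.

A *gadget* consists of a vertex set $Q$, a linear forest on $Q$, and one stub designated as *spare*. A tour $C$ *respects* the gadget if it induces exactly this forest on $Q$ and the spare stub is not an edge of $A\cup B$.

### 3.1. Splitters

Label the vertices by consecutive integers along $H$. An *$H$-link* is a path of one of the forms
$$(i,\,i+1),\qquad(i,\,i+2,\,i+1),\qquad(i+1,\,i,\,i+2).$$
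The first vertex listed is its *left end*, and the last is its *right end*. The last two forms are mirror images of each other.

An *$H$-splitter* consists of three links $U_1,U_2,U_3$ on consecutive intervals, in this order, together with the edge $g$ from the left end of $U_1$ to the right end of $U_2$. Either direction of $H$ may be used.

A splitter has at most 8 vertices and consists of two paths: the *body* $U_1+g+U_2$ and the *tail* $U_3$. The stub at the left end of the tail is the *outlet*. The stub at its right end is spare.

**Lemma 3.** *Let $C$ respect an $H$-splitter. Then the two body stubs and the outlet lie in $C\setminus H$ and are equivalent. If they and the spare stub are good, then every vertex of the splitter is good.*

*Proof.* The edge $g$ joins non-consecutive vertices. The body stubs and the outlet leave the interval $Q$ from interior vertices of that interval. Hence no edge of $C$ leaving one of the three links lies in $H$.

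We claim that each link $U$ has the following properties.

1. Every $T\in\mathcal T$ induces a connected graph on the vertices of $U$.
2. The $H$-edge leaving $U$ to the left is equivalent to the $C$-edge leaving $U$ at its left end. The same holds on the right.
3. Every edge of $H\triangle C$ meeting $U$ is equivalent to one of the two $C$-edges leaving $U$.

For a link with two vertices, this follows from (R3). By symmetry it remains to consider $U=(1,3,2)$.

Every $T\in\mathcal T$ contains $23$, so it cannot contain both $12$ and $13$. Thus $y_{12}\le y_{13}$, and $12\sim13$ by (R2). So $T$ contains exactly one of $12$ and $13$, which proves property 1. It follows that $T$ contains exactly one of the two other edges of $H\cup C$ at vertex $1$, so these two edges are equivalent. By (R3) at $3$ and at $2$, the edges $34$, $13$, $12$ and the $C$-edge leaving $U$ at $2$ are all equivalent. This proves the claim.

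Let $f$ be the $H$-edge between $U_1$ and $U_2$, and let $f'$ be the one between $U_2$ and $U_3$. By property 1, a tour in $\mathcal T$ containing both $f$ and $g$ would contain a cycle on at most 6 vertices. Hence $y_f\le y_g$, and so $f\sim g$.

By property 2, both body stubs are equivalent to $f$, while $g$ and the outlet are equivalent to $f'$. The last assertion follows from property 3. ∎

An $H$-splitter must also be compatible with the other tour $K$. Let $E$ be a linear forest on $Q$, and let $K[Q]$ be the set of edges of $K$ inside $Q$. An *obstruction* is a nonempty set $D\subseteq E\triangle K[Q]$ that has, at each vertex, equally many edges of $E$ and of $K$. An $H$-splitter, or a body, is *rigid* if it has no obstruction.

**Lemma 4.** *Any 41 consecutive vertices of $H$ contain a rigid $H$-splitter.*

*Proof.* We begin with an observation.

$(*)$ A path $(p,q,r,s)$ has an obstruction only if $pr,qs\in K$.

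Indeed, if $ps\in D$, then balance at $p$ and $s$ gives $pq\in D$ and $qs\notin D$, which violates balance at $q$. So $D$ contains $pr$ or $qs$, say $pr$. Then $pq\in D$, and hence $qs\in D$.

*Step 1: every interval $\{1,\dots,5\}$ contains a rigid body whose interval ends at $5$.*

- The links $(2,3),(4,5)$ give the body $(3,2,5,4)$. By $(*)$, it is rigid unless $24,35\in K$. So assume $24,35\in K$.
- The links $(1,2),(3,5,4)$ give the body $(2,1,4,5,3)$. An obstruction avoids vertex $3$, because $35\in K$. By $(*)$, this body is rigid unless $15\in K$. So assume also $15\in K$.
- The links $(1,2),(4,3,5)$ give the body $(2,1,5,3,4)$. Here $E\setminus K\subseteq\{12,34\}$, so an obstruction requires $13,24\in K$ or $14,23\in K$. Then $K$ contains the cycle $(1,3,5)$ or the cycle $(1,4,2,3,5)$, which is impossible.

*Step 2: choosing the tail.* It suffices to find a rigid body followed by a tail such that no obstruction of the splitter uses a tail edge. Label the given vertices $-20,\dots,20$, and let $w$ range over $[-10,10]$.

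Suppose that $\{w,w+1\}\in K$, or that $w$ has no $K$-neighbour in $[w-5,w-1]$. Then the tail $(w,w+1)$ works, with a body from Step 1. By this case and its mirror image, we may assume that every $w$ has one $K$-neighbour in $[w-5,w-2]$ and one in $[w+2,w+5]$.

If $\{w-2,w\}\in K$ for some $w$, take the tail $(w-2,w,w-1)$ and a body from Step 1. The only $K$-edge at $w$ inside the splitter belongs to $E$. So obstructions avoid $w$, and hence both tail edges.

Otherwise, shift the labels so that the $K$-edge going left from the central vertex becomes $05$, $36$ or $37$, according to its length. No $K$-edge within $\{1,\dots,7\}$ has length less than 3. Hence the body $(2,1,4,3)$ is rigid by $(*)$.

In the case $05$, take the tail $(5,6)$. Vertex $5$ has no $K$-neighbour in the splitter, so we are done.

In the case $36$, take the tail $(5,6)$ and put $j=6$. In the case $37$, take the tail $(5,7,6)$ and put $j=7$. In both cases, the only possible $K$-edge at $4$ inside the splitter is $14\in E$. So an obstruction avoids $4$. It therefore avoids $3$, whose only $E$-edge is $34$. It then avoids $j$, whose only $K$-neighbour in the splitter is $3$. Every tail edge contains $j$, so we are done. ∎

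### 3.2. Junctions

A *junction* is a gadget on at most 6 vertices of the following kind. One component of its forest is a single edge, whose two stubs are the *output* and the spare stub. Every other stub is designated an *$A$-input* or a *$B$-input*, with at most four of each. We require the following for both choices of $H$, every tour $C$ respecting the gadget, and every $T\in\mathcal T(H,C)$.

**(J1)** If the $H$-inputs are good, then the output is good.

**(J2)** If, in addition, the spare stub and all $H$-edges leaving the gadget are good, then all its vertices are good.

**Lemma 5.** *Every ball of radius 10 contains a junction.*

*Proof.* Label the vertices along $B$, with the centre of the ball labelled $1$.

If $\Gamma_A(i)=\Gamma_B(i)$ for $1\le i\le6$, then the links $(1,2),(3,4),(5,6)$ form a splitter for both tours. Make one body stub an $A$-input, the other a $B$-input, and the outlet the output. Lemma 3 gives (J1) and (J2).

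Otherwise we find an edge $vv'\in A\cup B$ for which the sets $X_H=\Gamma_H(v)\setminus\{v'\}$ satisfy
$$X_A\cap X_B=\emptyset,\qquad X_A\text{ spans no edge of }B,\qquad X_B\text{ spans no edge of }A.\tag{1}$$

Shift the labels so that $\Gamma_A(0)\ne\Gamma_B(0)$. If some $v\in\{-1,0,1\}$ lies on exactly one edge of $A\cap B$, let $vv'$ be that edge. If not, then $0$ lies on no edge of $A\cap B$, and therefore neither do $\pm1$. There are then three cases.

- If $\{0,2\}\notin A$, take $v=1$ and $v'\in\Gamma_A(1)$.
- If $\{-2,0\}\notin A$, take $v=-1$ and $v'\in\Gamma_A(-1)$.
- Otherwise $\Gamma_A(0)=\{-2,2\}$. Take $v=0$ and $v'=1$.

In every case (1) holds.

Let the gadget have vertex set $\{v,v'\}\cup X_A\cup X_B$ and the single edge $vv'$. The output is at $v$, the spare stub is at $v'$, and the stubs at $X_H$ are the $H$-inputs.

If the $H$-inputs are good, then the vertices of $X_H$ are good by (R1). Each $H$-edge at $v$ either ends in $X_H$ or equals $vv'\in C$. So $v$ is good, which proves (J1).

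Under the hypotheses of (J2), both $C$-edges at $v'$ are good, so $v'$ is good. By (1), every $H$-edge at a vertex of $X_K$ leaves the gadget or ends in a good vertex. Now (R1) gives (J2). ∎

### 3.3. Assembly

A *starter of order $m$* consists of the following pieces, pairwise at distance at least 3:

- $m$ junctions;
- $4m$ rigid $A$-splitters and $4m$ rigid $B$-splitters;
- $17m$ single vertices, called *spacers*.

Let $J$ be the set of all their vertices, so $|J|\le100m$.

For each $H$, join the bodies of the $H$-splitters end to end into one path. Call the added edges *chain edges*. Also join the $H$-inputs of the junctions to distinct outlets of $H$-splitters. The result is a linear forest in which the $m$ single edges carrying the outputs are still components.

A tour $C$ *fits* the starter if it contains this forest and joins every remaining stub of a splitter or junction to a spacer, except that outputs may be joined to vertices outside $J$. Such a tour respects all the gadgets. Fix a chain edge $r_H$ between two $H$-splitters.

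**Lemma 6.** *Let $C$ fit the starter, let $T\in\mathcal T(H,C)$, and suppose that $r_H$ is good. Then:*

*(a) all outputs are good;*

*(b) if all vertices outside $J$ are good, then $T=H$.*

*Proof.* By Lemma 3, all body stubs and outlets of $H$-splitters are equivalent to $r_H$. Hence all $H$-inputs are good, and (J1) gives (a).

For (b), note that every $H$-edge leaving a piece ends outside $J$, so it is good. By (R1) the spacers are good, and hence so are the spare stubs. By Lemma 3 and (J2), all vertices of $H$-splitters and junctions are good.

Thus $D=T\triangle H$ lies in the subgraph of $H\cup C$ induced on the vertices of the $K$-splitters. In this subgraph, the only edges between different splitters are the chain edges, and they are bridges. All degrees in $D$ are even, so $D$ contains no bridge. The part of $D$ in each $K$-splitter is therefore empty or an obstruction. By rigidity, $D=\emptyset$. ∎

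## 4. The main construction

A *signing* is a map $V\to\{+1,-1\}$. An edge is *monochromatic* if its ends have the same sign, and *bichromatic* otherwise.

**Proposition 7.** *For all $\gamma,\varepsilon\in(0,1)$ there is $\eta\in(0,1)$ such that the following holds for large $n$. Suppose that a signing $\beta$ has at most $\eta n$ monochromatic edges in $B$ and at least $\gamma n$ bichromatic edges in $A$. Then $A$ and $B$ have at least $n^{(1-\varepsilon)n}$ common neighbours.*

The proof occupies this section. Fix the constants
$$h=\Big\lceil\frac{100}{\gamma}\Big\rceil,\quad k=10^8,\quad \kappa=\frac{\gamma\varepsilon}{10^{40}h},\quad \eta=\frac{\kappa}{10^{6}k^{24}},\quad M=\Big\lceil\frac{1000h}{\eta}\Big\rceil,\quad L=kM,$$
and put $N=\lfloor\kappa n\rfloor$. Implied constants may depend on $\gamma$ and $\varepsilon$.

### 4.1. Pumps and random times

An *$H$-pump* is a subpath $I$ of $H$ with four marked edges $e_1,e_2,e_3,e_4$, in this order, pairwise at distance at least 2. Here $e_1$ and $e_4$ are the first and last edges of $I$. Write $e_2=uu'$ and $e_3=v'v$, where $u,u',v',v$ occur in this order.

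The five *pump edges* are $e_1,\dots,e_4$ and $uv$. Note that $uv\notin A\cup B$. Their eight endpoints are the *pump vertices*. Distances to a pump are measured to the whole path $I$.

Among any 22 disjoint edges of $H$, each is at distance 1 from at most six others. So four of them are the marked edges of a pump.

**Candidates.** Orient $A$. At least $\gamma n/2$ of its edges go from $\beta$-sign $+$ to $\beta$-sign $-$, and these edges are disjoint. Split them into groups of 22 consecutive ones, discarding a remainder. The groups span disjoint subpaths of $A$, and at most $\gamma n/100$ of these have more than $h$ vertices.

We thus obtain at least $\gamma n/100$ disjoint $A$-pumps with at most $h$ vertices each. All five edges of each such pump are $\beta$-bichromatic, since $\beta(u)=+1$ and $\beta(v)=-1$. At most $17h$ vertices lie within distance 2 of any one pump. So we can choose $N$ of them pairwise at distance at least 3. Call these the *candidates*.

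The *zone* of a candidate consists of its pump vertices and their $B$-neighbours. Zones are disjoint and have at most 24 vertices each.

**Times.** Cut each of $A$ and $B$ into $\lceil n/M\rceil$ *segments*, which are paths with at most $M$ vertices. Give each segment an independent uniformly random time in $\{0,\dots,L-1\}$. Let $t_H(x)$ be the time of the $H$-segment containing $x$.

A candidate is *active* if any two values of $t_B$ on its zone have cyclic distance less than $M$ modulo $L$. This has probability at least $k^{-24}$. Let $\mu$ be the expected number of active candidates, and put $m=\lfloor10^{-5}\mu\rfloor$. Then
$$\eta n\le m\le10^{-5}N.$$

**The other pieces.** Independently of the times, choose $1000m$ $B$-pumps and a starter of order $m$. We require that these pumps, the pieces of the starter and all candidates are pairwise at distance at least 3.

This can be done greedily. By Lemmas 4 and 5 and the remark on 22 edges, every ball of radius 50 contains a piece of each required kind with at most 50 vertices. All candidates and pieces together have at most $2hN$ vertices. Since $5^{52}\cdot2hN<n$, there is always a vertex at distance more than 52 from everything chosen so far.

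From now on, a *pump* is a chosen $B$-pump or an active candidate. Let $F$ be the set of all pump edges. It is a linear forest on $W=V\setminus J$, and stubs in $W$ are taken with respect to $F$. A vertex of $W$ is *ordinary* if it is not a pump vertex. The distance conditions give:

**(P)** If $x$ is a pump vertex and $xz\in(A\cup B)\setminus F$, then $z$ is ordinary.

### 4.2. Senders and receivers

We define signings $\tau_A$ and $\tau_B$. Start with $\tau_B=\beta$, and with a signing $\tau_A$ that has at most one monochromatic edge in $A$. Then make two changes.

1. In each $H$-pump, consider the three subpaths of $I$ between consecutive marked edges. Redefine $\tau_H$ to alternate on each of them, with $\tau_H(u)=\tau_H(v)=-1$.
2. Set $\tau_A=+1$ on all pump vertices of $B$-pumps.

Let $\Delta_H$ be the number of $\tau_H$-monochromatic edges in $H\setminus F$. The first change creates no such edge, so
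$$\Delta_B\le\eta n\le m,\qquad \Delta_A\le1+16000m.$$

Now obtain $\sigma_H:W\to\{\pm1\}$ from $\tau_H$ as follows. Simultaneously change to $-1$ the sign of every ordinary vertex of sign $+1$ that has an $H$-neighbour in $J$ or an $H$-neighbour of sign $+1$.

Call $x\in W$ an *$H$-sender* if $\sigma_H(x)=+1$, and an *$H$-receiver* otherwise. By (P) and the construction, we have:

**(S1)** If $x$ is an $H$-sender and $xz\in H\setminus F$, then $z$ is an $H$-receiver.

**(S2)** All pump vertices of $B$-pumps are $A$-senders. Every pump edge of an $A$-pump has an end that is a $B$-sender.

The excess of stubs at senders over stubs at receivers is
$$b_H=\sum_{x\in W}\sigma_H(x)\,(2-\deg_Fx).$$

**Lemma 8.** *$\mathbb E\,b_A\ge0$ and $\mathbb E\,b_B\ge0$.*

*Proof.* Since $H$ is 2-regular,
$$\sum_{x\in V}\tau_H(x)(2-\deg_Fx)=\sum_{xz\in H\setminus F}\big(\tau_H(x)+\tau_H(z)\big)-\sum_{xz\in F\setminus H}\big(\tau_H(x)+\tau_H(z)\big).$$
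The first sum on the right is at least $-2\Delta_H$. Consider the second term, including its minus sign. Each $H$-pump contributes $+2$, through its edge $uv$. For $H=B$, each $A$-pump contributes $0$. For $H=A$, each $B$-pump contributes at least $-10$.

Discarding $J$ lowers the left side by at most $2|J|$. Passing to $\sigma_H$ changes at most $2\Delta_H+2|J|$ signs, and each change lowers it by 4. Hence
$$b_B\ge2000m-10\Delta_B-10|J|>0$$
and
$$\mathbb E\,b_A\ge2\mu-10000m-10(1+16000m)-1000m>0,$$
because $\mu\ge10^5m$. ∎

### 4.3. Local propagation

For an $H$-receiver $z$, define $Z_H(z)$ to be

- $\{z\}$, if $z$ is ordinary;
- the vertex set of $I$, if $z$ is a pump vertex of an $H$-pump with path $I$;
- the zone of the pump, if $H=B$ and $z$ is a pump vertex of an $A$-pump.

By (S2), there is no other case. For an $H$-sender $x$, let $Z_H(x)$ be the union of the sets $Z_H(z)$ over all $xz\in H\setminus F$. This is well defined by (S1).

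**Lemma 9.** *Let $C\supseteq F$ be a tour, let $T\in\mathcal T(H,C)$, and let $x\in W$. If all stubs at $H$-receivers in $Z_H(x)$ are good, then $x$ is good.*

*Proof.* For an ordinary receiver, this is (R1). For a receiver that is a pump vertex, it suffices by (R1) to show that the five edges of its pump are good.

Consider first an $H$-pump. The marked edges lie in $H\cap C$, so they are good. By (S1), each edge of $I$ between $u'$ and $v'$ has an end that is a receiver. The $C$-edges at this end are stubs or marked edges, so this end is good. Thus $T$ contains the whole subpath of $I$ from $u$ to $v$. A tour contains no shorter cycle, so $uv\notin T$. Hence $uv$ is good.

Now let $H=B$ and consider an $A$-pump. Let $w$ be a sender among its pump vertices. By (P) and (S1), each $B$-edge at $w$ either lies in $F\subseteq C$ or ends at an ordinary receiver in the zone. In both cases the edge is good, so $w$ is good. By (S2), all five pump edges are good.

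Finally, let $x$ be a sender. Each $H$-edge at $x$ lies in $F$ or ends at a receiver that is good by the preceding cases. So $x$ is good by (R1). ∎

### 4.4. Labels and cells

Define the *delay* $d_H(x)$ of $x\in W$ as follows. It is $0$ for $H$-receivers. It is $M$ if $H=B$ and $x$ is a $B$-sender in the zone of an active candidate. It is $1$ for all other $H$-senders. Put
$$\lambda_H(x)=\big(t_H(x)+d_H(x)\big)\bmod L\ \in\{0,\dots,L-1\}.$$

Call $x$ *late* if, for some $H$, it is an $H$-sender and some $H$-receiver $z\in Z_H(x)$ has $\lambda_H(z)\ge\lambda_H(x)$. Let $\Lambda$ be the number of late vertices.

**Lemma 10.** *$\mathbb E\Lambda\le m/10$.*

*Proof.* Discard every vertex from which, for some $H$, a different $H$-segment can be reached in at most $h$ steps along $H$. This discards at most $4h\lceil n/M\rceil$ vertices. Let $x$ be a remaining $H$-sender.

If $d_H(x)=1$, then $Z_H(x)$ lies in the $H$-segment of $x$. So $H$ can make $x$ late only if $t_H(x)=L-1$. This accounts for at most $2n/L$ vertices in expectation.

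If $d_H(x)=M$, then $H=B$ and $x$ lies in the zone of an active candidate. The set $Z_B(x)$ is contained in the union of this zone and $\Gamma_B(x)$. So all values of $t_B$ on $Z_B(x)$ have cyclic distance less than $M$ from $t_B(x)$. Hence $B$ does not make $x$ late if $M\le t_B(x)<L-M$.

Activity is unchanged when a constant is added to all $B$-times modulo $L$. Conditional on the candidate being active, $t_B(x)$ is therefore uniform. So the second case accounts for at most $24\mu\cdot2M/L=48\mu/k$ vertices in expectation. Altogether,
$$\mathbb E\Lambda\le4h\lceil n/M\rceil+2n/L+48\mu/k\le m/10.\qquad∎$$

Partition $W$ into $L^2$ *cells* according to the value $q=(\lambda_A(x),\lambda_B(x))$. Let $b_H(q)$ be the contribution of cell $q$ to $b_H$.

Add one constant to all $A$-times and another to all $B$-times, modulo $L$. This preserves the distribution of the times. It leaves $F$, the signs and the delays unchanged, and it translates the cell indices. By Lemma 8, therefore,
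$$\mathbb E\,b_H(q)=L^{-2}\,\mathbb E\,b_H\ge0\qquad\text{for every }q.$$

Changing the time of one segment changes the times of at most $M$ vertices and the activity of at most $M$ candidates. The activity of a candidate affects $F$, signs and delays only within distance 1 of it. So $b_H(q)$ changes by $O(1)$. By the Efron–Stein inequality, $\operatorname{Var}b_H(q)=O(n)$. Consequently the total deficit
$$\Theta=\sum_q\sum_{H}\max\{0,-b_H(q)\}$$
has expectation $O(\sqrt n)$. By Lemma 10, we can fix the times so that
$$4\Lambda+\Theta\le m/2.\tag{2}$$

### 4.5. Building the tour

The *type* of a stub at $x\in W$ is $(\sigma_A(x),\sigma_B(x))$. Two stubs are *compatible* if they lie at non-late vertices of the same cell and, for each $H$, at least one of them lies at an $H$-sender. Thus type $++$ may be paired with any type, and $+-$ may be paired with $-+$.

Consider a cell $q$ with $\Lambda_q$ late vertices. Let $n_{++},n_{+-},n_{-+},n_{--}$ count the stubs of each type at its non-late vertices. Pair $+-$ with $-+$ as far as possible. Then pair the remaining stubs of types other than $++$ with stubs of type $++$, as far as possible. Finally, pair the remaining stubs of type $++$ with each other.

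The number of these stubs left unpaired is at most
$$\max\{1,\ n_{--}+|n_{+-}-n_{-+}|-n_{++}\}\le1+2\Lambda_q+\sum_H\max\{0,-b_H(q)\}.$$
Indeed, the second entry of the maximum on the left is the larger of $-b_A(q)$ and $-b_B(q)$, computed without the late vertices. Including the stubs at late vertices, (2) shows that at most $L^2+m/2$ stubs in $W$ are unpaired.

Add a *pairing edge* to $F$ for each pair. The resulting multigraph on $W$ consists of paths and cycles, where loops and double edges count as cycles. Each cycle contains a pairing edge.

Suppose that two different cycles contain pairing edges with the same cell and the same pair of types. Exchanging partners merges the two cycles and preserves compatibility. So we may assume that there are at most $5L^2$ cycles. Delete one pairing edge from each. This leaves a spanning linear forest on $W$ with at most $11L^2+m/2\le m$ free stubs.

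Join these stubs to distinct outputs of the starter. Each output lies on its own one-edge component, so no cycle arises. We now have a linear forest covering all vertices except the spacers. Its free stubs all belong to splitters or junctions, and there are at most $32m+2m$ of them. So it consists of at most $17m$ paths.

Arrange these paths cyclically and connect consecutive ones through one or more spacers, using every spacer once. The result is a tour $C$ with the following property.

**(C)** The tour fits the starter and contains $F$. Every stub in $W$ is occupied by an output or by a pairing edge between compatible stubs.

**Lemma 11.** *Every tour $C$ satisfying (C) is adjacent to both $A$ and $B$.*

*Proof.* Fix $H$, and let $T\in\mathcal T(H,C)$ be a tour for which $r_H$ is good. By Lemma 6(a), all outputs are good.

We show by induction on $\lambda_H(z)$ that all stubs at each $H$-receiver $z$ are good. A stub at $z$ that is not an output is a pairing edge $zx$. By compatibility, $x$ is a non-late $H$-sender with $\lambda_H(x)=\lambda_H(z)$. All $H$-receivers in $Z_H(x)$ therefore have smaller labels than $z$, and their stubs are good by induction. By Lemma 9, $x$ is good, and hence so is $zx$.

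Lemma 9 now shows that every vertex of $W$ is good. Lemma 6(b) gives $T=H$, and Lemma 2 gives adjacency. ∎

### 4.6. Counting common neighbours

The number $P$ of pairing edges in $C$ satisfies
$$P\ge n-2|J|-|F|\ge n-5200m-5N\ge(1-6\kappa)n.$$

Orient $C$. Classify its pairing edges by their cell and the ordered pair of types of their stubs. There are $\nu\le16L^2$ nonempty classes, say of sizes $d_1,\dots,d_\nu$.

Deleting the pairing edges leaves $P$ directed paths. Regard each path as an arc from the class of the preceding pairing edge to the class of the following one. Then $C$ is an Euler circuit of the resulting digraph.

Conversely, every Euler circuit of this digraph concatenates the paths into an oriented tour satisfying (C). Different circuits give different oriented tours. By Lemma 11, the BEST theorem and the multinomial theorem, the number of common neighbours is at least
$$\frac12\prod_{i=1}^{\nu}(d_i-1)!\ \ge\ \frac{(P-\nu)!}{2\,\nu^{P}}\ \ge\ n^{(1-6\kappa-o(1))n}\ \ge\ n^{(1-\varepsilon)n}.$$
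This proves Proposition 7. ∎

## 5. Proof of Theorem 1

We may assume $\varepsilon<1$. Let $\eta_1$ be the constant of Proposition 7 for $\gamma=1/3$. Choose a signing $\alpha$ with at most one monochromatic edge in $A$, and a signing $\beta$ with at most one monochromatic edge in $B$.

If at least $\eta_1n/2$ edges of $A$ are $\beta$-bichromatic, apply Proposition 7 to $\beta$ with $\gamma=\eta_1/2$.

Otherwise, each of $\alpha$ and the pointwise product $\alpha\beta$ has at most $\eta_1n/2+1\le\eta_1n$ monochromatic edges in $A$. At least $n-1$ edges of $B$ are $\beta$-bichromatic, and each of them is bichromatic for exactly one of $\alpha$ and $\alpha\beta$. So one of these two signings has at least $n/3$ bichromatic edges in $B$. Apply Proposition 7 to it with $\gamma=1/3$ and the roles of $A$ and $B$ exchanged.

In both cases, $A$ and $B$ have at least $n^{(1-\varepsilon)n}$ common neighbours once $n$ exceeds a bound depending only on $\varepsilon$. Together with the non-adjacent pair from Section 1, this gives $\operatorname{diam}S_n=2$ for all sufficiently large $n$. ∎
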